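# Graphs with no large induced fan are χ-bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with bounded clique number and sufficiently large chromatic number contains an induced path and a vertex with at least $k$ neighbours on it. This settles a conjecture of Davies, previously known for $k\le 3$. It also proves, for every $\ell$, the conjecture of Aboulker and Bousquet that graphs with no cycle having exactly $\ell$ chords are χ-bounded.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A *$k$-wheel* is a hole together with a vertex having at least $k$ neighbours on it. A *$k$-fan* is an induced path together with a vertex having at least $k$ neighbours on it.

Aboulker, Radovanović, Trotignon and Vušković [2] studied propeller-free graphs as a step towards understanding wheel-free graphs, and proved that they are 3-colourable. Trotignon [14] asked whether graphs with no 3-wheel are χ-bounded, and Scott and Seymour [13] conjectured this for $k$-wheels for every $k$. Both statements are false, because Burling graphs contain no wheel. This was shown by Davies [6], and independently by Pournajafi and Trotignon and by Scott and Seymour (see [6]).

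Davies [6] conjectured that the statement becomes true when the hole is replaced by an induced path. His conjecture strengthens that of Aboulker and Bousquet [1] on cycles with exactly $\ell$ chords. The best previous results known to us are as follows.

- The fan conjecture holds for $k\le3$, by the structure theorem of Trotignon and Vušković [15] for graphs with no cycle with a unique chord.
- It holds if a complete bipartite graph is also excluded. This is due to Bousquet and Thomassé [4] for triangle-free graphs, and to Scott and Seymour in general (see [6]).
- The chord conjecture holds for $\ell=1$ [15] and $\ell=2,3$ [1]. Lee, Letzter and Pokrovskiy [9] proved it for $\ell\ge10^{14}$ and for $\ell$ of the form $a(a-2)$.

We prove both conjectures in full.

**Theorem 1.** *For all $k$ and $\kappa$ there is $c$ such that every graph $G$ with $\omega(G)\le\kappa$ and $\chi(G)>c$ contains a $k$-fan.*

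**Corollary 2.** *For every $\ell\ge1$, the graphs with no cycle having exactly $\ell$ chords are χ-bounded. It suffices to exclude such cycles in which all chords have a common end.*

For the corollary, take an $(\ell+2)$-fan and a minimal subpath containing $\ell+2$ neighbours of its centre.

**Outline.** Section 3 shows that if certain stars can always be joined by an induced path, then the graph can be divided into classes of which each vertex sees few. Section 4 uses this to bound the chromatic number of any set dominated by a suitably linked family of paths and holes, which we call a scaffold. Section 5 reduces the theorem to graphs that locally have small chromatic number. Sections 6 and 7 construct a scaffold in such graphs.

We use two substantial external results: Matoušek's $(p,q)$-theorem [10] and the main lemma of Abrishami et al. [3]. We also borrow ideas from Gyárfás's path argument [7], the templates of Kierstead and Penrice [8], control by balls [12], and multicovers [5]. The proof gives no explicit value of $c$.

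## 2. Conventions and tools

Fix $k\ge3$, and suppose that Theorem 1 fails. Choose $\kappa$ least such that the class $\mathcal C$ of graphs with no $k$-fan and clique number at most $\kappa$ has unbounded chromatic number. Then closed neighbourhoods of vertices have bounded chromatic number throughout $\mathcal C$. Every vertex has fewer than $k$ neighbours on an induced path, and at most $k$ on a hole.

Two vertex sets *touch* if they intersect or are joined by an edge. Otherwise they are *anticomplete*. We write $N^r(Q)$ for the set of vertices at distance exactly $r$ from $Q$. The *span* of a subset of a path is the smallest subpath containing it.

A *chain* is a sequence of connected sets in which exactly the consecutive pairs touch. A shortest path from the first set to the last, within their union, is induced and meets every set of the chain.

### Small and large

To avoid long hierarchies of constants, we work with a sequence $G=(G_n)$ of graphs in $\mathcal C$ and a nonprincipal ultrafilter on the indices. Vertices, sets and families are sequences of such objects. Statements are meant for almost all $n$.

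A *constant* does not depend on $n$. A quantity is *bounded* if it is at most a constant, and *many* means not boundedly many. A vertex set is *small* if its chromatic number is bounded, and *large* otherwise. We use the following rules.

- **Uniformity.** If a quantity is bounded for each member of a family, then one constant bounds it for all members: take a maximiser in each $G_n$. In particular, a conclusion that holds whenever many objects are given holds whenever some constant number are given.
- **Refining.** If a large set is divided into boundedly many parts, one part is large. If it is partitioned into small sets, we can pass to a large subset on which every part is stable.
- **Thinning.** A digraph of bounded outdegree, or bounded indegree, has bounded chromatic number. So among many objects, each conflicting with boundedly many others, there are many with no conflicts.

Ramsey's theorem applied to many objects yields many objects. For example, many vertices include many pairwise nonadjacent ones.

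**Lemma 2.1.**

(i) *For constants $r,m$ there is $M$ such that every array of distinct vertices $(e_J:J\in[M]^r)$ has a stable subarray of side $m$.*

(ii) *For each constant $m$ there is $s$ such that, among many pairwise disjoint $s$-sets, there are many having $m$-subsets whose union is stable.*

*Proof.* By the product Ramsey theorem, we may assume that adjacency of $e_J$ and $e_{J'}$ depends only on the coordinatewise comparison of $J$ and $J'$. Each comparison pattern is realised by all pairs in some sequence of $\kappa+1$ points. So no pattern gives edges, which proves (i).

For (ii), regard the sets as rows. Pass to many rows such that adjacency depends only on the two columns and the comparison of the two rows. Now apply (i), with $m\ge 2$, to the first $s$ rows. ∎

### Bounded VC-dimension

A *Gyárfás tree* of a connected set $A$ with root $r$ is the spanning tree defined recursively as follows. The children of $r$ are all its neighbours in $A$. Each component of $A\setminus N[r]$ is assigned to one child that touches it, and we recurse on each child together with its components.

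Paths from the root in this tree, called *root paths*, are induced. An edge between the subtrees of two distinct children of a node has one of those children as an end.

Call a family $\mathcal Q$ of vertex sets *tame* if, for some constant $d$, the sets $N[Q]$ with $Q\in\mathcal Q$ have $O(m^d)$ traces on every $m$-set.

**Lemma 2.2.** *The following families are tame, with constants depending only on $k$ and $\kappa$: all single vertices; any pairwise anticomplete induced paths or holes; the root paths of a Gyárfás tree.*

*Proof.* Say that a family is *shattered* if, for every subfamily, some vertex touches exactly its members. By the Sauer–Shelah lemma and duality of VC-dimension (see [11]), it suffices to bound the size of shattered subfamilies.

We start with an observation. Given sufficiently many nonempty sets $S_1,S_2,\dots$ of size less than $k$ on a path, there are $i<j<l$ such that

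$$\text{some minimal subpath meeting both } S_i \text{ and } S_l \text{ also meets } S_j. \tag{1}$$

Indeed, after passing to a subsequence and possibly reversing the indices, the first elements $f_i$ of the sets $S_i$ are equal or strictly increasing. The first case is trivial. In the second, choose $l\ge3$ such that $S_1$ avoids the subpath from $f_{l-1}$ to $f_l$. Then take the subpath from the last element of $S_1$ before $f_l$ to $f_l$.

Suppose that pairwise anticomplete induced paths $P_{a,i}$, with $a\in[k+1]$ and $i\in[M]$, are shattered, where $M$ is sufficiently large. For $J\in[M]^{k+1}$, let $e_J$ touch exactly the paths $P_{a,J_a}$. By Lemma 2.1 we may assume that the $e_J$ are pairwise nonadjacent.

Consider three points that agree in coordinate $a$, with value $\mu$, and increase in every other coordinate. By the product Ramsey theorem, we may assume that whether their neighbourhoods in $P_{a,\mu}$ satisfy (1) depends only on $a$. By the observation, they always do.

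Choose a middle value $\mu$ and distinct values $i_0,\dots,i_k$ alternately below and above it. Write $e(a,i)$ for the vertex whose $a$th coordinate is $\mu$ and whose other coordinates are $i$. For $a\le k$, join $e(a,i_{a-1})$ to $e(a,i_a)$ by the subpath of $P_{a,\mu}$ given by (1). For $a<k$, join $e(a,i_a)$ to $e(a+1,i_a)$ by a minimal subpath of $P_{k+1,i_a}$. The result is an induced path containing $k$ neighbours of $e_{(\mu,\dots,\mu)}$, a contradiction.

This handles anticomplete paths. Single vertices follow by Ramsey's theorem. Holes follow because a hole is a path plus a vertex.

Finally, suppose that many root paths are shattered. Among them are many, $R_1,R_2,\dots,R_*$, such that for $a<b$ the last common vertex of $R_a$ and $R_b$ depends only on $a$. The paths $R_a\setminus R_*$ become pairwise anticomplete when their first vertices are deleted. By the cases already proved, vertices not touching $R_*$ realise only polynomially many subfamilies. This is a contradiction. ∎

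Matoušek [10] proved the following. If a set system has dual shatter function $o(m^q)$ and $p\ge q$, then its finite subfamilies of nonempty sets in which some $q$ of every $p$ sets intersect have transversals of bounded size. We use the dual form.

**Lemma 2.3.** *Let $d\ge1$, and let $\mathcal S$ be a family of subsets of $U$ with $O(m^d)$ traces on every $m$-set. Then either $U$ is covered by boundedly many singletons and members of $\mathcal S$, or $U$ has many elements, no $d+1$ of which lie in one member of $\mathcal S$.*

## 3. Stars, wedges and independent covers

Let $X$ be a vertex set, and let $\mathcal W$ be a family of vertex sets closed under taking subsets. A *star* is a pair $(u,W)$ with $u\in X$, $W\in\mathcal W$ and $W\subseteq N(u)$. Its *centre* is $u$ and its *leaves* are the vertices of $W$. For a constant $s$, consider the following property.

**(L)** If $(u_a,W_a)$ are many stars with $|W_a|=s$, and $u_a$ has no neighbour in $W_b$ for $a\ne b$, then some induced path contains $u_a$ and a vertex of $W_a$ for $k$ values of $a$.

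**Lemma 3.1.** *Suppose that $X$ is large, (L) holds, $r\ge s$ is a constant, and every vertex of $X$ is the centre of a star with $9r$ leaves. Then some large $X'\subseteq X$ has a partition into classes $Z$, with sets $W_Z\in\mathcal W$ of size $r$, such that:*

(a) *$W_Z$ is complete to $Z$ and has no neighbour in $X'\setminus Z$;*

(b) *for $Z\ne Z'$, each vertex of $W_Z$ has fewer than $s$ neighbours in $W_{Z'}$;*

(c) *every vertex of $G$ has neighbours in boundedly many classes.*

*Proof.* We first note the following, for any constant $r'\ge s$.

(∗) *If $(u_a,W_a)$ are many stars with $3r'$ leaves, and $u_a$ has fewer than $r'$ neighbours in $W_b$ for $a\ne b$, then no vertex is adjacent to all the $u_a$ or complete to all the $W_a$.*

To see this, enumerate each $W_a$. By Ramsey's theorem, we may assume that the neighbourhood of $u_b$ in $W_a$ depends only on whether $b<a$ or $b>a$. Deleting these two subsets leaves at least $s$ leaves in each star, and (L) gives a $k$-fan.

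Call two vertices *$m$-mates* if their common neighbourhood contains a member of $\mathcal W$ of size $m$. Let $I\subseteq X$ be maximal such that no two of its members are $3r$-mates. By (∗) with $r'=3r$, every vertex of $G$ has boundedly many neighbours in $I$.

Next, every vertex $v$ is an $s$-mate of boundedly many members of $I$. Otherwise there are many stars $(j,W_j)$ with $j\in I$, $|W_j|=s$ and $W_j\subseteq N(v)$. Each leaf has boundedly many neighbours in $I$. So, after thinning, (L) gives a $k$-fan centred at $v$.

Every $u\in X$ is a $3r$-mate of some $j(u)\in I$, possibly itself. Fix a witnessing set $W(u)$, and let $U_j=\{u:j(u)=j\}$.

Every vertex has neighbours in boundedly many sets $U_j$. Otherwise, take many neighbours $u_a$ with distinct $j(u_a)$. By the bound on $s$-mates, each $u_b$ has at least $s$ neighbours in only boundedly many sets $W(u_a)$. Thinning then contradicts (∗).

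Each $U_j$ is covered by the common neighbourhoods of boundedly many $r$-sets $W\in\mathcal W$ with $W\subseteq N(j)$. Otherwise, Lemmas 2.2 and 2.3 give many $u_a\in U_j$ such that each such $r$-set is complete to boundedly many of them. After thinning, $u_b$ has fewer than $r$ neighbours in $W(u_a)$ for $a\ne b$. Since $j$ is complete to all the $W(u_a)$, this contradicts (∗).

Partition each $U_j$ accordingly into classes $Z$, each complete to an $r$-set $W_Z\subseteq N(j)$. Then (c) holds. Put an arc from $Z$ to $Z'\ne Z$ if some vertex of $W_Z$ has a neighbour in $Z'$ or at least $s$ neighbours in $W_{Z'}$. This digraph has bounded outdegree. Colouring it and refining gives (a) and (b). ∎

**Lemma 3.2.** *Let a large set $X$ be partitioned into classes, each contained in the neighbourhood of a vertex, so that each vertex of $X$ has neighbours in boundedly many classes. Let $\lambda$ be a labelling of $X$ with small fibres. Then $X$ contains many pairwise anticomplete induced paths $x_au_ax'_a$ such that all $u_a$ lie in one class, $\lambda(x_a)\ne\lambda(x'_a)$, and no class contains ends of two of the paths.*

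*Proof.* Refine so that classes and fibres are stable. A *wedge* is an induced path $xux'$ with $\lambda(x)\ne\lambda(x')$. Suppose that some class contains the middles of many wedges, no two of which have ends in a common class. Then thinning makes them pairwise anticomplete, as required.

Otherwise, for each class $Z$, there are boundedly many other classes that together contain an end of every wedge with middle in $Z$. Colouring the resulting digraph and refining gives a large set with no wedge.

Within this set, two neighbours of a vertex are adjacent whenever their labels differ. So a closed neighbourhood has at most $\kappa$ labels, and the closed neighbourhoods of adjacent vertices have the same labels. Each component therefore meets at most $\kappa$ fibres. Hence the set is small, a contradiction. ∎

An *independent cover* of $X$ of length $m$ consists of sets $A_i,Y_i$ for $i\in[m]$, disjoint from each other and from $X$, such that:

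- $A_i$ is connected, and every vertex of $Y_i$ has a neighbour in $A_i$;
- every vertex of $X$ has a neighbour in each $Y_i$;
- $A_i$ is anticomplete to $X$ and to $A_j\cup Y_j$ for $j\ne i$.

**Proposition 3.3.** *There is $m=m(k,\kappa)$ such that every set with an independent cover of length $m$ is small.*

*Proof.* Let $\mathcal W$ consist of the subsets of $\bigcup Y_i$ with at most one vertex in each $Y_i$. Let $s$ be given by Lemma 2.1(ii) for subsets of size $k$.

To verify (L), choose $k$ stars with pairwise nonadjacent centres, and $k$ leaves in each, such that all these leaves form a stable set and the stars use the same indices $i_1,\dots,i_k$. Let $B_a$ consist of $A_{i_a}$ and the leaves of $u_a$ and $u_{a+1}$ in $Y_{i_a}$. Then $u_1,B_1,u_2,\dots,B_{k-1},u_k$ is a chain, which gives (L).

Put $r=5ks$ and $m=9r$, and suppose that $X$ is large. Apply Lemma 3.1, and refine so that the classes are stable and all $W_Z$ use the same $r$ indices. Apply Lemma 3.2 with $\lambda(x)$ the class of $x$, and take $k$ of its paths.

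For $a=1,\dots,k-1$ in turn, consider the sets $W_Z$ for the classes of $x'_a$ and $x_{a+1}$. Choose an unused index $i$ whose vertices $w,w'$ in these two sets are nonadjacent to all leaves chosen before. By (b), fewer than $k+4ks$ indices are excluded. Put $B_a=A_i\cup\{x'_a,w,w',x_{a+1}\}$. Again $u_1,B_1,\dots,u_k$ is a chain. Since the $u_a$ have a common neighbour, we obtain a $k$-fan. ∎

## 4. Scaffolds

Let $\mathcal F$ be a family of pairwise anticomplete induced paths and holes, called *cells*, whose union $F$ is disjoint from $X$. Vertices of $F$ are *ports*, and we write $\varphi(x)=N(x)\cap F$. Suppose that certain subsets of cells have been declared *rich*.

A *fork* $(B,u,B')$ consists of a vertex $u$ and two anticomplete connected sets, each containing a neighbour of $u$ but not $u$ itself. It is *rich* if both $B$ and $B'$ contain a rich set. We call $\mathcal F$ a *scaffold* for $X$ if the following hold.

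- **(S1)** Every cell is rich. Any two anticomplete nonempty cliques in a cell, all of whose vertices have neighbours in $X$, lie in anticomplete connected rich subsets of that cell.
- **(S2)** Let $(B_a,u_a,B'_a)$, $a\in[k]$, be pairwise anticomplete rich forks in $X\cup F$ with $u_a\in X$, each having at most six vertices in $X$ and meeting at most three cells. Then some induced path contains each $u_a$ and a neighbour of $u_a$ in $B_a\cup B'_a$.
- **(S3)** The sets $\varphi(x)$, $x\in X$, are nonempty and of bounded size.
- **(S4)** The neighbourhood in $X$ of each cell is small.

Fix a scaffold. A *gadget* is an induced path in $X$ consisting of a vertex $u$ and ends $x,x'$, each equal or adjacent to $u$. It comes with chosen ports $p\in\varphi(x)$ and $q\in\varphi(x')$, lying in cells $C$ and $C'$, and it must be of one of two types.

- **Type (a).** $C\ne C'$. Either $x'=u$ or $x'$ has no neighbour in $C$. Either $x=u$ or $x$ has no neighbour in $C'$.
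- **Type (b).** $C=C'$. Either $x=u=x'$ and $p,q$ are distinct and nonadjacent, or $x,x'\ne u$ and $\varphi(x)\cap C$, $\varphi(x')\cap C$ are anticomplete cliques.

**Lemma 4.1.** *Given many pairwise anticomplete gadgets whose chosen ports are all distinct, some induced path contains the vertex $u$ of $k$ of them. If in each gadget $u$ has no neighbour in $C\cup C'$, the path also contains $x$ or $x'$ from each of these $k$ gadgets.*

*Proof.* We may assume that the gadgets $\Gamma_a$ have the same type, that the cells $C_a$ are all equal or all distinct, and likewise for the $C'_a$. By thinning, a cell that varies with $a$ touches no other gadget. Write $[x]=\{x\}\setminus\{u\}$.

Suppose that the ports $p_a$ lie on a common subpath $P$ of a cell; for a hole, first delete one vertex. Consider the spans of the sets $N(\Gamma_a)\cap P$. Either many of them are pairwise anticomplete, or many contain a common vertex $z$. In the second case, replace $P$ by a component of $P-z$ containing many of the corresponding $p_a$. Each retained gadget loses a neighbour in $P$. After boundedly many steps we reach the first case, and we say that the gadgets are *in series* on $P$.

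*All cells vary.* In type (a), apply (S2) to the forks $([x_a]\cup C_a,\ u_a,\ [x'_a]\cup C'_a)$. In type (b), use the two rich sets from (S1) in place of $C_a$ and $C'_a$.

*Type (a), both cells fixed.* Put the gadgets in series on $P\subseteq C$ and on $P'\subseteq C'$. By the Erdős–Szekeres theorem, we may assume that they are numbered in order along both. Let

$$B_a=\begin{cases}[x_a]\cup P[p_a,p_{a+1}]\cup[x_{a+1}]&\text{for odd }a,\\ [x'_a]\cup P'[q_a,q_{a+1}]\cup[x'_{a+1}]&\text{for even }a.\end{cases}$$

Then $u_1,B_1,u_2,B_2,\dots$ is a chain.

*Type (a), exactly one cell fixed, say $C$.* Put the gadgets in series on $P\subseteq C$. Apply (S2) to the following forks, for odd $a$:

$$\big([x'_a]\cup C'_a,\ \ u_a,\ \ [x_a]\cup P[p_a,p_{a+1}]\cup\Gamma_{a+1}\cup C'_{a+1}\big).$$

*Type (b), cell fixed.* Run the procedure above, keeping both ports on $P$ as long as possible. If some deleted vertex separates $p_a$ from $q_a$ for many $a$, the two components play the roles of two fixed cells in type (a). Otherwise we end with both ports on $P$ and the gadgets in series. By symmetry, assume that $p_a$ precedes $q_a$. Then the sets $B_a=[x'_a]\cup P[q_a,p_{a+1}]\cup[x_{a+1}]$ give a chain as before.

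In every case the path contains, for $k$ gadgets, both $u$ and a neighbour of $u$ in $\Gamma\cup C\cup C'$. This proves both assertions. ∎

**Lemma 4.2.**

(i) *No vertex has many neighbours $x\in X$ with pairwise disjoint pairs of nonadjacent ports in the sets $\varphi(x)$.*

(ii) *No large $X'\subseteq X$ has a partition into classes, each contained in the neighbourhood of a vertex, such that every vertex of $X'\cup F$ has neighbours in boundedly many classes.*

*Proof.* For (i), pass to a stable set of neighbours and regard them as one-vertex gadgets.

For (ii), let $\lambda(x)$ be the set of cells touched by $x$. Refine so that these sets have equal size, and apply Lemma 3.2. Each end of each resulting path has a port in a cell that the other end does not touch. So the paths are gadgets of type (a). Each port is chosen boundedly often, so we may thin until all chosen ports are distinct. Lemma 4.1 gives a $k$-fan. ∎

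**Proposition 4.3.** *Every set with a scaffold is small.*

*Proof.* Suppose that $X$ is large. Enumerate $\varphi(x)=\{\varphi_1(x),\dots,\varphi_m(x)\}$, and refine so that $m$ and the adjacencies among these ports do not depend on $x$. By (S4), we may also assume:

$$\text{for each } i,\text{ adjacent vertices of } X \text{ have their } i\text{th ports in different cells.}\tag{2}$$

Say that $i$ *determines* $j$ if each value of $\varphi_i$ occurs with boundedly many values of $\varphi_j$. This relation is transitive, and indices of adjacent ports determine each other. Pass to a large subset maximising the number of such pairs. Then no new pair appears on any large subset.

By Lemma 4.2(i), each port $c$ has a bounded set $M(c)$ of ports such that $\varphi(x)\setminus M(c)$ is a clique whenever $c\in\varphi(x)$. Refining shows that, for each $i$, the indices not determined by $i$ correspond to a clique.

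**Case 1: some index $j$ is determined by all indices.**

Partition $X$ by the value of $\varphi_j$. Each port has neighbours in boundedly many classes. By Lemma 4.2(ii), for any constant, only a small set of vertices have neighbours in fewer than that number of classes.

Vertices from sufficiently many distinct classes can be thinned to any prescribed number with pairwise anticomplete sets $\varphi$. In particular, some vertex has many such neighbours. So Lemma 4.2(i) shows that the sets $\varphi(x)$ are cliques.

Let $\mathcal W$ consist of the subsets of $X$ whose members have pairwise anticomplete sets $\varphi$. For any constant, all but a small set of vertices are centres of stars with that number of leaves.

We verify (L). Let $n_0$ be a constant number of gadgets sufficient for Lemma 4.1. For suitable $s$, Lemma 2.1(ii) gives $n_0$ stars with pairwise nonadjacent centres and $2n_0$ leaves each, such that all these leaves form a stable set. Choose two leaves in each star, with distinct ports throughout. This gives pairwise anticomplete gadgets. By (2), the second assertion of Lemma 4.1 applies, and (L) follows.

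Lemma 3.1 now contradicts Lemma 4.2(ii).

**Case 2: no index is determined by all indices.**

Choose $i$ such that every index determined by $i$ also determines $i$, and choose $j$ not determining $i$. No index is determined by both $i$ and $j$. Hence $\varphi(x)$ is the union of two anticomplete cliques, one containing $\varphi_i(x)$ and the other $\varphi_j(x)$.

Call these two vertices the *first* and *second* ports of $x$, and ignore the others. Neither determines the other on any large subset. Order the cells, and refine (exchanging names if necessary) so that the first cell of $x$ never comes after its second. By (2), adjacent vertices share at most one cell. A shared cell is the first cell of one vertex and the second cell of the other.

By Lemma 4.2(i), there is a constant $\nu$ such that, for every $w$, some $\nu$ ports meet the port pairs of all neighbours of $w$ in $X$. Let $\sigma\ge\nu$ be a sufficiently large constant. For $Y\subseteq X$, let $K_Y(w)$ be the set of ports $c$ such that the neighbours of $w$ in $Y$ with port $c$ have more than $\sigma$ different other ports. Then $|K_Y(w)|\le\nu$.

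*Claim. Every large $Y\subseteq X$ has a large subset $Y'$ with the following property. If $uw$ is an edge in $Y'$, the ports of $u$ are $c$ and $\bar c$, and $w$ does not touch the cell of $\bar c$, then $c\in K_Y(w)$.*

Fix a port $c$ and a position, first or second. Consider the edges $uw$ in $Y$ that violate the property with $c$ in that position. Each is a gadget of type (a), with chosen ports $\bar c$ and $q$, where $q$ is the port of $w$ in the same position as $c$. By (2), $q\ne c$.

Suppose that many of the pairs $\{\bar c,q\}$ are disjoint. Each $w$ is adjacent to at most $\sigma$ of the corresponding vertices $u$. By thinning and Ramsey's theorem, many of these gadgets are pairwise anticomplete. Lemma 4.1 then gives a $k$-fan centred at $c$.

So a bounded set $M'(c)$ meets all these pairs. The vertices with $\bar c\in M'(c)$ form a small set, because on this set one port determines the other. Discard them. Colour the ports with boundedly many colours so that each $c$ differs from the other members of $M'(c)$. Then refine so that all first ports have one colour and all second ports have one colour. This proves the claim.

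Apply the claim to $X$ to obtain $Y_1$, and to $Y_1$ to obtain $Y_2$. Consider an edge in $Y_1$. If its ends share no cell, both ports of each end belong to $K_X$ of the other end. If they share a cell, the port of each end in that cell belongs to $K_X$ of the other end. Two facts follow.

- (α) For each edge in $Y_1$, the first port of some end belongs to $K_X$ of the other end. The same holds for second ports.
- (β) For $u\in Y_1$, every $c\in K_{Y_1}(u)$ lies in a cell of $u$. Otherwise, every neighbour of $u$ in $Y_1$ with port $c$ would have its other port in $K_X(u)$, which has size at most $\sigma$.

Every vertex $u\in Y_2$ with a neighbour in $Y_2$ has $K_{Y_1}(u)\ne\emptyset$. By (β) and symmetry, we may assume that for a large set of such $u$, some member of $K_{Y_1}(u)$ lies in the first cell of $u$. Each of these $u$ has more than $\sigma$ neighbours in $Y_1$ with a common second port and distinct first ports. By (2), these neighbours are pairwise nonadjacent.

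Since second ports do not determine first ports, many of these $u$ have a common second port and distinct first ports. Take $\lfloor\sigma/10\rfloor$ of them. Greedily give each two neighbours $w,w'$ as above, with anticomplete first cliques, so that all chosen vertices have distinct first ports. Each path $wuw'$ is a gadget, using the first ports of its ends.

By (α), at least a $1/(6\nu+1)$ fraction of these gadgets are pairwise anticomplete. For sufficiently large $\sigma$, Lemma 4.1 gives a $k$-fan centred at the common second port. ∎

**Corollary 4.4.** *Suppose that all cells are single vertices, (S1) and (S2) hold, and every vertex of $X$ has a neighbour in $F$. Then $X$ is small.*

*Proof.* Condition (S4) is automatic. By Proposition 4.3, the vertices with fewer than 18 ports form a small set. Suppose that the remaining set is large. Let $\mathcal W$ consist of all subsets of $F$. Then (S2) gives (L) with $s=2$. Apply Lemma 3.1 with $r=2$, and retain just one port from each $W_Z$. This is a scaffold for a large set, a contradiction. ∎

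## 5. Making second neighbourhoods small

**Lemma 5.1.** *Let $P$ be a path and $X$ a large set. For $x\in X$, let $p(x)\in S(x)\subseteq P$, where the sets $S(x)$ have bounded size and $p$ has small fibres. Then there are a subpath $I$ and a large $X'\subseteq X$ with $p(X')\subseteq I$, such that each vertex lies in the span of $S(x)\cap I$ for only a small set of $x\in X'$.*

*Proof.* Choose $I$ and a large $X'$ with $p(X')\subseteq I$, minimising $\max_{x\in X'}|S(x)\cap I|$. Suppose that $z$ lies in the span for a large set of $x$. Then some component of $I-z$ contains $p(x)$ for a large subset of these $x$. For each of them it omits an element of $S(x)\cap I$, contrary to minimality. ∎

**Lemma 5.2.** *For constants $\ell,m'$ there is $m$ with the following property. Let $P_1,\dots,P_m$ be pairwise anticomplete induced paths, and let $X$ be large. For $x\in X$ and $j\in[m]$, let $p_j(x)\in P_j$. Let $E_j(x)$ be a set of at most $\ell$ vertices outside the paths, anticomplete to $P_i$ for $i<j$. Suppose that, for each vertex $v$ and each $j$, only a small set of $x$ have $p_j(x)=v$ or $E_j(x)$ touching $v$.*

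*Then there are $m'$ indices, subpaths $I_j\subseteq P_j$ and a large $X'\subseteq X$ such that, for $x\in X'$ and distinct chosen indices $i,j$, we have $p_j(x)\in I_j$ and $E_i(x)$ is anticomplete to $I_j$.*

*Proof.* Apply Lemma 5.1 to each $P_j$ in turn, with $S(x)$ consisting of $p_j(x)$ and the neighbours of $\bigcup_iE_i(x)$ on $P_j$. Call the resulting subpaths $I_j$ and the spans $J_j(x)$. Enumerate each $E_i(x)$, and refine so that whether its $c$th element touches $I_j$ does not depend on $x$.

By Ramsey's theorem, either the conclusion holds or there are $2k+1$ indices, renamed $0,\dots,2k$, and one $c$ such that the $c$th element of $E_i(x)$ touches $I_j$ whenever $i<j$. Assume the latter. Put $Q_j=I_{2j}$ for $j\in[k]$, and relabel the spans accordingly. Let $f_j(x)$ be the $c$th element of $E_{2j-1}(x)$, and let $f_0(x)$ be that of $E_0(x)$. Then $f_j(x)$ touches $Q_l$ exactly when $l\ge j$.

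We choose vertices $g_1,\dots,g_{k-1}$ while shrinking $X$ and the paths. We keep $X$ large and $J_l(x)\subseteq Q_l$ for all $x$ and $l$. Orient $Q_1$ arbitrarily.

At step $j$, choose $g_j$ among the vertices $f_j(x)$ so that its first neighbour on $Q_j$ is as late as possible. Cut off $Q_j$ after that neighbour. Discard the small set of $x$ for which $g_j$ touches some $J_l(x)$ or some $f_l(x)$. Each remaining $J_j(x)$ meets the shortened $Q_j$ and avoids its last vertex, so it lies inside it.

For each $l>j$, refine so that all $J_l(x)$ lie in one component of $Q_l\setminus N(g_j)$, and replace $Q_l$ by this component. When $l=j+1$, also retain one neighbour of $g_j$ adjoining the component on the old path, and make it the first vertex.

At the end, $Q_1g_1Q_2\cdots g_{k-1}Q_k$ is an induced path. For any remaining $x$, the vertex $f_0(x)$ has a neighbour in every $Q_l$. This is a $k$-fan, a contradiction. ∎

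A hereditary class is *2-controlled* if the chromatic number of its members is bounded by a function of the largest chromatic number of a ball of radius 2. We use the following consequence of the main technical lemma in [3, Section 2.3].

**Theorem 5.3 (Abrishami et al.).** *A 2-controlled hereditary class has bounded chromatic number if all the following hold:*

- *clique numbers and chromatic numbers of neighbourhoods are bounded;*
- *some Burling graph is excluded as an induced subgraph;*
- *for some $m$, the sets having an independent cover of length $m$ with all $|A_i|=1$ have bounded chromatic number.*

The following graphs with marked vertices are Burling graphs [3, Section 2.1]. The graph $B'_1$ is an edge with one end marked. To obtain $B'_{j+1}$ from $B'_j$, add for each marked vertex $a$ a new copy of $B'_j$ and a vertex $b^a$. Join $b^a$ to $N(a)$ and to the marked vertices of the new copy. All marks are retained.

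We claim that $B'_{j+1}$ contains a $j$-fan with marked centre, whose path has exactly one marked vertex, at an end. Choose a marked $a$ with a neighbour $v$. For $j=1$, use the path $b^ava$ and the marked vertex of the new copy. For $j>1$, take a fan in the new copy by induction and extend its path by $b^a,v,a$. Hence $\mathcal C$ excludes a Burling graph.

**Proposition 5.4.** *We can choose $G$ large so that every ball of radius 2 is small, and $N^2(P)$ is small for every induced path $P$.*

*Proof.* By Proposition 3.3 and Theorem 5.3, $\mathcal C$ is not 2-controlled. So we can choose $G$ large with all balls of radius 2 small.

Suppose that no large induced subgraph has the second property. Starting with $V_0=V(G)$, choose an induced path $P_j$ in $G[V_{j-1}]$ whose set $V_j$ of vertices at distance exactly 2 in that graph is large. For $x\in V_m$, choose a path $x\,y_j(x)\,p_j(x)$ in $V_{j-1}$ with $p_j(x)\in P_j$. Apply Lemma 5.2 with $E_j(x)=\{y_j(x)\}$. It gives independent covers of large sets, of any constant length. This contradicts Proposition 3.3. ∎

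## 6. Towers and anchors

Fix $G$ as in Proposition 5.4, and consider three further properties.

- **(P1)** $N[P]$ is small for every induced path $P$.
- **(P3)** $N^3(P)$ is small for every induced path $P$.
- **(B3)** Every ball of radius 3 is small.

Given Proposition 5.4, these properties are inherited by induced subgraphs, and (P3) implies (B3). Pass to a large induced subgraph satisfying as many of them as possible. Then each property either holds in $G$ or fails in every large induced subgraph.

A *tower* in a large set $V_0$ is a sequence of levels $(A_i,Y_i,V_i)$. These are disjoint subsets of $V_{i-1}$ such that:

- $V_i$ is large, and $A_i$ is connected and anticomplete to $V_i$;
- each $x\in V_i$ has a chosen neighbour $y_i(x)\in Y_i$, which has a chosen neighbour $q_i(x)\in A_i$.

We always construct levels, and *rays* $R_i(x)\subseteq A_i$, in the following way.

*If (P3) holds*, take distance layers from a vertex in a large component of $G[V_{i-1}]$. Let $V_i$ be a large layer, $Y_i$ the preceding layer, and $A_i$ the union of all earlier layers. Let $R_i(x)$ be the root path to $q_i(x)$ in a fixed Gyárfás tree of $A_i$.

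*If (P3) fails*, take an induced path $P_i$, the *trunk*, whose third neighbourhood in $G[V_{i-1}]$ is large. If (B3) fails, take $P_i$ to be a single vertex. Within $G[V_{i-1}]$, put $A_i=N[P_i]$, $Y_i=N^2(P_i)$ and $V_i=N^3(P_i)$. Delete from $V_i$ the small set of vertices at distance 2 from $P_i$ in $G$. Put $R_i(x)=P_i\cup\{q_i(x)\}$.

In both cases rays are connected, and the rays of a level form a tame family. Rays of the same level intersect, and rays of different levels are anticomplete.

Fix a *main tower* in $V(G)$ with $2k$ levels. Put $V=V_k$ and $X=V_{2k}$. For $x\in X$, put

$$L(x)=\{x,y_1(x),\dots,y_{2k}(x)\}.$$

A *hub* is a vertex of $G$ or a ray of the main tower. By Proposition 5.4, each hub touches $L(x)$ for only a small set of $x\in X$. Likewise, each hole $H$ touches $L(x)$ for only a small set of $x$ anticomplete to $H$.

By Lemma 2.2, fix $d\ge1$ such that the hubs, together with any family of pairwise anticomplete holes, are tame with exponent $d$. Put $\Delta=d+1$. Call $S\subseteq X$ *diverse* if every hub touches $L(x)$ for fewer than $\Delta$ vertices $x\in S$. By Lemma 2.3, every large subset of $X$ has a diverse subset with many elements.

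Fix a constant $t>4k^2(4k+6)\Delta$.

**Lemma 6.1.** *Let $J$ be a set of $k$ levels. Let $(B_a,u_a,B'_a)$, $a\in[k]$, be pairwise anticomplete forks contained in $V_j$ for all $j\in J$. Let $U$ be a set of at most $10k$ vertices. Suppose that each of the $2k$ sides $B$ of the forks has a diverse set of $t$ vertices $x$ touching $B$, such that $\{x\}\cup\{y_j(x):j\in J\}$ touches no vertex of the forks outside $B\cup U$. Then some induced path contains each $u_a$ and a neighbour of $u_a$ in $B_a\cup B'_a$.*

*Proof.* Choose one such $x$ for each side, independently and uniformly. Each choice has $2k+1$ vertices in $L(x)$ and $2k$ rays. By diversity and a union bound, we can choose so that no $L(x)$ touches $U$, the set $L$ of another choice, or a ray of another choice.

Assign distinct levels $j\in J$ to $a=1,\dots,k-1$. If $x,x'$ were chosen for $B'_a$ and $B_{a+1}$, put

$$D_a=B'_a\cup\{x,y_j(x)\}\cup R_j(x)\cup R_j(x')\cup\{y_j(x'),x'\}\cup B_{a+1}.$$

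Then $u_1,D_1,u_2,\dots,u_k$ is a chain. All neighbours of $u_a$ in it belong to $B_a\cup B'_a$. ∎

Now suppose that $\mathcal F$ is a family of pairwise anticomplete cells in $X$, and that every vertex of $G$ has boundedly many neighbours in their union. Suppose also that each cell $C$ has boundedly many designated *anchors*: vertices $x\in X$ that touch $C$.

The *contact set* of an anchor $x$ is the set of vertices of $C$ touching $L(x)$. Declare a subset of $C$ rich if it contains the contact sets of a diverse set of $t$ anchors.

**Lemma 6.2.** *Such a family can be partitioned into boundedly many subfamilies, each with the following properties. For an anchor $x$ of one of its cells, $L(x)$ touches no other cell of the subfamily. The conclusion of (S2) holds for any $k$ pairwise anticomplete rich forks in $V$, each having at most ten vertices outside the cells of the subfamily.*

*Proof.* Put an arc from $C$ to $C'\ne C$ if $L(x)$ touches $C'$ for some anchor $x$ of $C$. This digraph has bounded outdegree, and its colour classes have the first property. For the second, apply Lemma 6.1 with $J=\{1,\dots,k\}$ and with $U$ the set of fork vertices outside the cells. ∎

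## 7. Proof of Theorem 1

### 7.1 When (P1) fails

Choose an induced path $P\subseteq X$ with a large set $X_0\subseteq X\setminus P$ of neighbours. For $x\in X_0$, let $p(x)$ be a neighbour on $P$, and let $S(x)$ be the set of vertices of $P$ touching $L(x)$. By Lemma 5.1, after shrinking $P$ and $X_0$, each vertex lies in the span of $S(x)$ for only a small set of $x$.

Cut $P$ greedily into consecutive intervals, each minimal subject to containing $S(x)$ for a diverse set of $t$ vertices $x\in X_0$. There may be one leftover interval at the end.

Each interval $I$ has a small neighbourhood in $X_0$. Indeed, if $x$ has a neighbour in $I$, then either the span of $S(x)$ contains an end of $I$, or $S(x)$ lies in the interior of $I$. Vertices of the first kind form a small set. Those of the second kind include no diverse $t$-set, so they also form a small set.

Number the intervals consecutively. Each $x$ touches fewer than $k$ of them. So we may refine until, for some residue $\rho$ modulo $3k$, no vertex of $X_0$ touches an interval numbered $\rho-1$, $\rho$ or $\rho+1$ modulo $3k$.

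Take as cells the subpaths strictly between successive intervals numbered $\rho$ modulo $3k$. The anchors of a cell are the vertices of the diverse sets belonging to its first and last intervals. Only a small subset of $X_0$ has no neighbour in a cell.

Condition (S1) holds because the first and last intervals of a cell are rich and anticomplete to $X_0$. Conditions (S3) and (S4) also hold. By Lemma 6.2, some subfamily is a scaffold for a large set. This contradicts Proposition 4.3.

### 7.2 When (P1) holds

Define constants, for $a=k,k-1,\dots,1$, by

$$s_a=t+k\Delta+50\Delta\sum_{b>a}s_b,\qquad T=4s_1+10.$$

We build a family $\mathcal F$ of holes greedily. A hole $H\subseteq X$, with a diverse set of $T$ anchors, is *good* for the current family if:

- **(H1)** $H$ is partitioned into $T$ arcs, one for each anchor, and each arc contains the contact set of its anchor.
- **(H2)** Each hole already in $\mathcal F$ touches $L(x)$ for fewer than $\Delta$ anchors $x$ of $H$.
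- **(H3)** If (B3) holds, the anchors lie on $H$. Otherwise, every arc has at most 12 vertices.

Let $F$ be the union of the chosen holes. If (B3) holds, let $D$ consist of the vertices $y_j(x)$, where $k<j\le2k$ and $x$ is an anchor of a chosen hole. Otherwise let $D=\emptyset$. Add good holes anticomplete to $F\cup D$ for as long as possible.

**Lemma 7.1.** *Every vertex touches fewer than $k$ holes of $\mathcal F$.*

*Proof.* Suppose that $v$ has neighbours $u_a\in H_a$ for $a\in[k]$, with the holes listed in order of selection. Let $B_a,B'_a$ be the subpaths of $H_a-u_a$ that start next to $u_a$ and run in the two directions through the next $s_a$ complete arcs. These form pairwise anticomplete forks.

Consider the $s_a$ anchors of these arcs on one side. Discard each $x$ for which $L(x)$ touches an earlier $H_b$. By (H2), this loses fewer than $k\Delta$ anchors.

If (B3) holds, the anchors and their vertices $y_j(x)$ with $j>k$ are anticomplete to all later holes. If (B3) fails, the $b$th fork has at most $50s_b$ vertices. In that case, also discard each $x$ for which $L(x)$ touches a later fork. By diversity, this loses at most $50\Delta\sum_{b>a}s_b$ anchors.

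At least $t$ anchors remain on each side. Lemma 6.1, with $J=\{k+1,\dots,2k\}$ and $U=\emptyset$, gives a $k$-fan centred at $v$. ∎

**Lemma 7.2.** *When the process stops, $X\setminus N[F\cup D]$ is small.*

*Proof.* Suppose that this set is large. We find a good hole in it, using a second tower inside it, with a sufficiently large constant number of levels. Mark the parts of this tower with primes. Put

$$z_j(x)=\begin{cases}y'_j(x)&\text{if (B3) holds},\\ x&\text{otherwise,}\end{cases}\qquad E_j(x)=L(z_j(x))\cup\{x,y'_j(x)\}.$$

*Step 1: earlier holes.* Let $\Psi(z)$ be the set of holes of $\mathcal F$ touching $L(z)$. By Lemma 7.1, these sets have bounded size. We arrange pairwise disjoint bounded sets $\Phi_j\subseteq\mathcal F$ such that

$$\text{each hole outside } \Phi_j \text{ belongs to } \Psi(z_j(x)) \text{ for only a small set of } x.\tag{3}$$

If (B3) fails, take $\Phi_j=\emptyset$.

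If (B3) holds, proceed as follows immediately after constructing level $j$. Shrink $V'_j$ to a large set for which $\Phi_j=\bigcap_{x\in V'_j}\Psi(z_j(x))$ is as large as possible. This gives (3). Then delete from $V'_j$ the small set of vertices $z$ with $\Psi(z)\cap\Phi_j\ne\emptyset$. This makes later sets $\Phi_i$ disjoint from $\Phi_j$.

Let $X'$ be the final set of the second tower. By (3), we may discard a small set so that $\Psi(z_j(x))\cap\Phi_i=\emptyset$ for all $x\in X'$ and $i\ne j$.

*Step 2: small sets.* We arrange $2T$ levels for which each of the following subsets of $X'$ is small:

1. for a vertex $v$, the set of $x$ such that $v$ touches some $E_j(x)$;
2. for a ray $Q$ of the main tower, or a hole $Q\in\mathcal F\setminus\bigcup\Phi_i$, the set of $x$ such that $Q$ touches some $L(z_j(x))$;
3. for a ray $R$ at level $i$ of the second tower, the set of $x$ such that $R$ touches some $E_j(x)$ with $j\ne i$.

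Holes are covered by (3). For vertices and rays there are three cases.

If (P3) holds, then $E_j(x)$ lies within distance 2 of $x$, and all rays are induced paths anticomplete to $X'$. The assertions follow from (P3) and Proposition 5.4.

If (B3) fails, then $E_j(x)\subseteq N[x]$ and every ray has two vertices. The assertions follow because balls of radius 2 are small.

Suppose that (B3) holds and (P3) fails. The sets of the first kind are small by (B3), so only the trunks need attention. By construction, no main trunk touches any $L(z)$, and $E_j(x)$ is anticomplete to $P'_i$ for $i<j$. Apply Lemma 5.2 to the trunks $P'_j$, with $p_j(x)$ a neighbour of $q'_j(x)$ on $P'_j$. Retain $2T$ levels, and replace their trunks in the rays by the resulting subpaths. Now $E_j(x)$ touches no trunk of another retained level, and the assertions follow.

*Step 3: choosing vertices.* By Lemmas 2.2 and 2.3, there are many vertices of $X'$ such that each set listed in Step 2 contains boundedly many of them. By thinning, we may assume the following for distinct chosen $x,\tilde x$:

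$$E_j(x)\text{ is anticomplete to every } E_i(\tilde x),\text{ and to } R'_i(\tilde x)\text{ whenever } i\ne j.\tag{4}$$

We may further assume:

$$\text{no hub, and no hole of }\mathcal F\setminus\textstyle\bigcup\Phi_i,\text{ touches sets } L(z_j(x)) \text{ for } \Delta \text{ distinct chosen } x.\tag{5}$$

Here $j$ may vary with $x$. To obtain (5), order the chosen vertices. Colour each increasing $\Delta$-tuple by the set of tuples of levels for which it violates (5), and apply Ramsey's theorem.

Suppose that the homogeneous colour is nonempty. Take $\Delta$ consecutive groups of $m$ chosen vertices. All $m^\Delta$ transversals violate (5). Each hub or hole accounts for boundedly many of them, and its trace determines which. But there are only $O(m^d)$ traces on the $O(m)$ vertices involved. Since $\Delta=d+1$, this is impossible for sufficiently large $m$.

*Step 4: the hole.* Take chosen vertices $x_1,\dots,x_{2T}$, and number the retained levels modulo $2T$. Put

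$$S_a=\{y'_{a-1}(x_a),\,x_a,\,y'_a(x_a)\},\qquad Q_a=R'_a(x_a)\cup R'_a(x_{a+1}).$$

These sets are connected and pairwise disjoint. By (4), exactly the consecutive pairs touch in the cyclic sequence $S_1,Q_1,\dots,S_{2T},Q_{2T}$.

Replace each $Q_a$ by a shortest path in it from a neighbour of $S_a$ to a neighbour of $S_{a+1}$. Join successive paths by shortest paths through the sets $S_a$. This produces a hole $H$ anticomplete to $F\cup D$.

For each even $a$, the hole contains $y'_j(x_a)$ for some $j\in\{a-1,a\}$. Take $z_j(x_a)$ as an anchor. By (4), its contact set lies in the arc of $H$ within $Q_{a-1}\cup S_a\cup Q_a\cup S_{a+1}$. This proves (H1). If (B3) fails, each of these four sets has at most three vertices, so (H3) holds in both cases.

By (5), the anchors are diverse, and (H2) holds for holes outside $\bigcup\Phi_i$. The anchors use distinct levels. So, by Step 1, a hole in $\Phi_i$ touches the set $L$ of at most one anchor. Thus $H$ is good, a contradiction. ∎

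We now finish the proof. By Lemma 7.1, every vertex has boundedly many neighbours in $F$, so Lemma 6.2 applies to $\mathcal F$.

The holes satisfy (S1). Indeed, deleting two anticomplete nonempty cliques from a hole leaves two nonempty paths, one of which contains at least $2t+1$ complete arcs. Delete a vertex from a middle arc of this path and any vertex from the other path. This splits the hole into the two required rich sets.

Suppose first that $N[F]\cap V$ is large. Since $F$ is 3-colourable, one of the subfamilies from Lemma 6.2 has a large neighbourhood in $V\setminus F$. It is a scaffold for this set, with (S4) supplied by (P1). This contradicts Proposition 4.3.

So $N[F]\cap V$ is small. By Lemma 7.2, the set $(X\cap N(D))\setminus N[F]$ is large. In particular, (B3) holds. Each vertex of $D$ is then adjacent to its own hole, so $D\subseteq N[F]\cap V$ is small. Also, each hole contributes boundedly many vertices to $D$.

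By refining, we obtain a stable set $D'\subseteq D$ dominating a large set $X^*\subseteq X\setminus N[F]$, such that the vertices of $D'$ belong to distinct holes in a single subfamily from Lemma 6.2. Each vertex of $D'$ touches only its own hole in that subfamily.

Regard the vertices of $D'$ as rich one-vertex cells for $X^*$. Condition (S1) is trivial. To verify (S2), enlarge each fork by adding the hole of each of its ports. The enlarged forks are still pairwise anticomplete rich forks, and their middle vertices gain no neighbours. Each has at most nine vertices outside the holes, so Lemma 6.2 gives the required path.

Corollary 4.4 now shows that $X^*$ is small. This final contradiction proves Theorem 1. ∎
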